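\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\bom}{\overline\Omega}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp conditions for global $C^2$ regularity]
{Sharp boundary conditions for global $C^2$ regularity in the second
boundary-value problem of Monge-Amp\`ere equations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper we find all moduli of continuity $\omega$ for which optimal
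transport potentials between convex $C^{1,\omega}$ domains, with positive Dini
densities, are always $C^2$ up to the boundary. In dimension two they are
exactly the Dini moduli. In higher dimensions the Dini condition is not enough,
even for constant densities, and the exact additional condition is
$\int_0(\log\omega(r)/\log r)^2\,dr/r=\infty$. For arbitrary convex domains we
show that the optimal map has modulus of continuity $r\exp(C\sqrt{|\log r|})$,
which is optimal in dimensions three and higher.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns convex solutions of the second boundary-value problem
\begin{equation}\label{MA}
\left\{\begin{array}{ll}
\det D^2u=f(x)/g(Du)&\quad\mbox{in }\Om,\\
Du(\Om)=\Om^*.&
\end{array}\right.
\end{equation}
Here $\Om,\Om^*\subset\R^n$, $n\ge2$, are bounded convex domains, and $f,g$ are
positive densities on $\bom,\overline{\Om^*}$ with the same mass. The solution
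is unique up to a constant, and $Du$ is the optimal map from $f$ to $g$ for the
quadratic cost \cite{Bre}. We ask how smooth the domains must be for $Du$ to be
a $C^1$ diffeomorphism of their closures.

For uniformly convex domains of class $C^2$ or better, global regularity is due
to Delano\"e \cite{De}, Caffarelli \cite{C96} and Urbas \cite{Ur}. Chen, Liu
and Wang obtained the $C^{2,\alpha}$ estimate for $C^\alpha$ densities on convex
$C^{1,1}$ domains \cite{CLW}, and on convex $C^{1,\alpha}$ domains in the plane
\cite[Theorem 1.1]{CLW2}. Collins and Tong \cite{CT} extended the latter result
to all dimensions by means of a monotonicity formula. As far as we know, theirs
are the weakest hypotheses under which global $C^2$ regularity has been proved.
The recent work \cite{CFT} gives pointwise $C^{1,1}$ criteria at corners, for
domains that approach their tangent cones at a $C^{1,\alpha}$ rate.

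A power rate matters in these arguments because normalising a sub-level set
multiplies the slope of the boundary by the eccentricity of that set. For a
linear equation this loss does not occur, and a Dini condition suffices. We
show that for \eqref{MA} the Dini condition is the correct one in the plane,
and that a second threshold appears when $n\ge3$.

By a \emph{modulus} we mean a continuous, concave, nondecreasing function
$\omega$ on $[0,\infty)$ vanishing only at $0$. We write $f\in C^\omega$ if
$|f(x)-f(\bar x)|\le C\omega(|x-\bar x|)$, and $\p\Om\in C^{1,\omega}$ if
$\p\Om$ is $C^1$ and its unit normal is in $C^\omega$. The two conditions are
\begin{gather}
\int_0^1\frac{\omega(r)}r\,dr<\infty,\tag{D}\label{D}\\
\int_0^{1/2}\Big(\frac{\log\omega(r)}{\log r}\Big)^2\frac{dr}r=\infty.
\tag{L}\label{L}
\end{gather}

Our main result is the following global $C^2$ estimate.

\begin{theorem}\label{thm1}
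Let $\omega$ satisfy \eqref{D}. Let $\Om,\Om^*\subset\R^n$ be bounded and convex
with $C^{1,\omega}$ boundaries, and let $f,g\in C^\omega$ be positive. If
$n\ge3$, suppose also that one of the two boundaries is $C^{1,\omega_1}$ for a
modulus $\omega_1$ satisfying \eqref{L}. Then the solution of \eqref{MA} belongs
to $C^2(\bom)$, and $C^{-1}I\le D^2u\le CI$. Moreover, for each $\alpha\in(0,1)$
and $r=|x-\bar x|\le\frac12$,
\begin{equation}\label{main}
|D^2u(x)-D^2u(\bar x)|\le C\Big(\int_0^r\frac{\omega(s)}s\,ds
+r^\alpha\int_r^1\frac{\omega(s)}{s^{1+\alpha}}\,ds\Big).
\end{equation}
The constant $C$ depends only on $\alpha$ and the data.
\end{theorem}

By the \emph{data} we mean $n$, the moduli, and an upper bound for the diameters
and reciprocal inradii of the domains, for $f^{\pm1},g^{\pm1}$, and for the
seminorms in the hypotheses. The case $\omega=\omega_1=r^\beta$, $\alpha>\beta$,
is the $C^{2,\beta}$ estimate of \cite{CLW2,CT}.

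The next result needs no smoothness of the domains.

\begin{theorem}\label{thm2}
Let $\Om,\Om^*\subset\R^n$ be bounded and convex, and let $f,g\in C^\omega$ be
positive, where $\omega$ satisfies \eqref{D}. Then, with $r=|x-\bar x|$ and
$d=\dist(x,\p\Om)$,
\begin{equation}\label{rough}
|Du(x)-Du(\bar x)|\le Cr\,e^{C\sqrt{|\log r|}},\qquad
|D^2u(x)|\le Ce^{C\sqrt{|\log d|}},
\end{equation}
where $C$ depends only on the data.
\end{theorem}

On arbitrary convex domains the known regularity is $C^{1,1-\epsilon}$ and
$W^{2,p}$. It was proved by Savin and Yu \cite{SY} in the plane for constant
densities, by Collins and Tong \cite{CT} under the hypotheses of Theorem
\ref{thm2}, and by Chen, Li and Wang \cite{CLiW} for continuous densities.

Our last result shows that both \eqref{D} and \eqref{L} are necessary.

\begin{theorem}\label{thm3}
Let $\omega$ be a modulus. In each of the following cases there are bounded
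convex $C^{1,\omega}$ domains $\Om,\Om^*\subset\R^n$ of equal volume for which
the solution of \eqref{MA} with $f=g=1$ is not in $C^{1,1}(\bom)$:
\begin{itemize}
\item[$(i)$] $n\ge2$ and \eqref{D} fails;
\item[$(ii)$] $n\ge3$ and \eqref{L} fails.
\end{itemize}
In case $(ii)$ one can arrange that $0\in\p\Om$, $Du(0)=0$, the normals of the
two domains at $0$ are orthogonal, and $|Du(x)|\ge|x|/\omega(|x|)$ for all small
$x$ on the inner normal of $\Om$.
\end{theorem}

The same construction shows that for $n\ge3$ the exponent $C\sqrt{|\log r|}$ in
\eqref{rough} cannot be replaced by any function that is $o(\sqrt{|\log r|})$;
see Remark \ref{rem}. We do not claim that \eqref{rough} is optimal in the
plane. Theorems \ref{thm1} and \ref{thm3} combine to give a characterisation.

\begin{corollary}
For a modulus $\omega$ the following are equivalent.
\begin{itemize}
\item[$(a)$] $u\in C^2(\bom)$ for all bounded convex $C^{1,\omega}$ domains in
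$\R^n$ and all positive Dini continuous densities.
\item[$(b)$] $u\in C^{1,1}(\bom)$ for all such domains when $f=g=1$.
\item[$(c)$] $\omega$ satisfies \eqref{D} and, if $n\ge3$, also \eqref{L}.
\end{itemize}
\end{corollary}

For example, $\omega(r)=\exp(-|\log r|^\beta)$ with $0<\beta\le1$ is always
admissible in the plane, but is admissible for $n\ge3$ exactly when
$\beta\ge\frac12$. No power of $|\log r|$ is admissible for $n\ge3$.

The proofs rest on three new points. First, the shape of the sub-level sets
changes at a rate that is square integrable in the logarithmic scale. This gives
Theorem \ref{thm2} and, through Hardy's inequality, obliqueness under \eqref{L}.
Second, at an oblique point the convexity of the domains pushes the eigenvalues
of the Hessian towards each other. We measure this by a Lyapunov function, which
lets an iteration close under \eqref{D} alone. Third, for $n\ge3$ a solution can
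drift along the hyperbolic rotations of a quadratic cone, and this produces the
examples in $(ii)$.

Several ingredients come from earlier work. Lemma \ref{mono} is an exponentially
weighted version of the monotonicity formula of \cite{CT}, where the uniform
density and the homogeneity of blow-ups are also obtained. The weighted integrals
appear for homogeneous potentials in \cite{CFT}. The splitting argument in Lemma
\ref{blow}, based on the Brascamp-Lieb inequality, is also found in \cite{CFT}.
Harmonic approximation at the boundary was used by Miura and Otto \cite{MO}. The
planar mixed coordinates in Lemma \ref{obl} are those of the classical partial
Legendre transform; see \cite{RS} for a recent use. Theorem \ref{thm3}$(i)$
reduces to the known failure of Hopf's lemma in convex non-Dini domains
\cite{AN}.

In \S2 we prove the uniform density, the eccentricity bound and the obliqueness,
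and we identify the blow-up limits. Theorems \ref{thm1} and \ref{thm2} are proved
in \S3, and the examples are constructed in \S4.

\section{Preliminary}

Throughout this section the hypotheses of Theorem \ref{thm2} hold. Constants
$c,C>0$ depend on the data, and $a\approx b$ means $ca\le b\le Ca$.

\subsection{Sub-level sets}
By \cite{C92a,C92b}, $u$ is an Alexandrov solution and $Du$ is a homeomorphism
from $\bom$ onto $\overline{\Om^*}$. Its inverse is $Dv$, where $v$ is the
Legendre transform of $u$. Put $F=f/g(Du)$. Given a base point $x_0\in\bom$, we
translate both domains and multiply $u$ by a constant so that
\[
x_0=0,\qquad Du(0)=0,\qquad u(0)=v(0)=0,\qquad F(0)=1.
\]
Let $S_h=\{x\in\bom:u\le h\}$ and $S_h^*=\{y\in\overline{\Om^*}:v\le h\}$, and
let $K_h$ be the convex hull of $S_h\cup(-S_h)$. We quote one more fact from
Caffarelli's theory (see \cite{C96}, \cite[\S3]{JS} and
\cite[Proposition 2.3(4)]{CT}): there is $C_0\ge1$, depending only on the data,
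such that at every base point
\begin{equation}\label{sym}
C_0^{-1}u(x)\le v(Du(x))\le C_0u(x)\qquad\mbox{for }x\in\bom.
\end{equation}

Here are some consequences, each of which also holds with $u$ and $v$ exchanged.
Since $x\cdot Du=u+v(Du)$, we have $u(\tau x)\le\tau^{1+1/C_0}u(x)$ for
$0\le\tau\le1$. Hence, with $\gamma=1/(1+C_0)$,
\begin{equation}\label{grow}
S_{kh}\subset k^{1-\gamma}S_h\qquad\mbox{for }k\ge1.
\end{equation}
Let $x\in S_h$ and $y=Du(\bar x)\in S^*_h$. The same inequality at the base point
$\bar x$, with $\tau=\frac12$, gives
\[
0\le u(x)+v(y)-x\cdot y\le
C\big[u(x)+u(\bar x)-2u\big(\tfrac{x+\bar x}2\big)\big]\le Ch .
\]
Therefore
\begin{equation}\label{dual}
|x\cdot y|\le Ch\qquad\mbox{for }x\in K_h,\ y\in S_h^*.
\end{equation}
As $S_1^*$ contains a ball of radius $c$, \eqref{grow} shows that $S_h^*$ contains
a ball of radius $ch^{1-\gamma}$ for $h\le1$. Thus \eqref{dual} and its
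counterpart give
\begin{equation}\label{hold}
|x|+|Du(x)|\le Cu(x)^\gamma .
\end{equation}
Since $u\le|x||Du|$ and the base point is arbitrary, $Du$ and $Dv$ are uniformly
H\"older continuous. In particular $F$ is Dini continuous.

We use the interior estimate of \cite{JW}: a strictly convex solution of
$\det D^2u=F$, with $F$ positive and Dini continuous, is $C^2$. The local bounds
for $D^2u$ and its modulus of continuity depend only on $n$, the bounds and
modulus of $F$, and the oscillation and modulus of convexity of $u$. In
particular $u\in C^2(\Om)$.

Finally, $|S_h|\approx|S_h^*|$ by \eqref{sym} and \eqref{grow}. So \eqref{dual}
and John's lemma imply
\begin{equation}\label{vol}
|K_h|\,|S_h|\le Ch^n,\qquad |S_h|\le Ch^{n/2}.
\end{equation}

\subsection{Uniform density and eccentricity}
Write $h=e^{-t}$ with $t\ge0$, and set
\[
w=x\cdot Du-2u=v(Du)-u,\qquad d\mu_t=h^{-n/2}e^{-u/h}\,dx\quad\mbox{on }\Om .
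\]
Define $\mu_t^*$ on $\Om^*$ in the same way from $v$, and let
\[
M(t)=\mu_t(\Om)+\mu_t^*(\Om^*),\qquad
b(t)=\Big(\int_\Om (w/h)^2\,d\mu_t\Big)^{1/2}.
\]

\begin{lemma}\label{mono}
We have $|S_h|\approx h^{n/2}$ for $h\le1$. Moreover, $M(t)$ has a finite limit
as $t\to\infty$, and $\int_0^\infty b^2\,dt\le C$.
\end{lemma}

\begin{proof}
Since $|S_{kh}|\le k^n|S_h|$ for $k\ge1$, we have
\begin{equation}\label{mom}
\int_\Om(1+u/h)^ke^{-u/(C_0h)}\,dx\le C_k|S_h|\qquad\mbox{for all }k\ge0.
\end{equation}
Hence $M\approx h^{-n/2}|S_h|\le C$. Also $b\le C$, because $|w|\le C_0u$.

Let $P\ge0$ be a homogeneous polynomial of degree $k$. As $\Om$ is convex and
$0\in\bom$, the integral of $\operatorname{div}(xPe^{-u/h})$ over $\Om$ is
nonnegative. This says that
\begin{equation}\label{div}
2\frac{d}{dt}\Big(h^{-k/2}\int P\,d\mu_t\Big)
=h^{-k/2}\int P\Big(n+k-\frac{2u}h\Big)d\mu_t
\ge h^{-k/2}\int P\,\frac wh\,d\mu_t .
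\end{equation}
Take $P=1$ and add the corresponding inequality for $v$. At $y=Du(x)$ we have
$y\cdot Dv-2v=-w(x)$, so
\[
2M'\ge h^{-n/2}\int_\Om\frac wh\big(e^{-u/h}-Fe^{-(u+w)/h}\big)dx .
\]
By \eqref{hold} and the concavity of $\omega$, we have
$|F-1|\le C(1+u/h)\,\omega(h^\gamma)$. By \eqref{mom}, replacing $F$ by $1$ costs
at most $C\omega(h^\gamma)M$. The resulting integrand is at least
$(w/h)^2e^{-C_0u/h}$. Thus
\[
M'(t)\ge c\,b(t+\log C_0)^2-C\omega(e^{-\gamma t})M(t).
\]
By \eqref{D}, $\omega(e^{-\gamma t})$ is integrable on $(0,\infty)$. Since
$M(0)\ge c$ and $M\le C$, all three assertions follow.
\end{proof}

By Lemma \ref{mono} and \eqref{vol}, $|K_h|\approx h^{n/2}$. John's lemma and
\eqref{dual} then provide, for each $h\le1$, a matrix $A$ such that
\begin{equation}\label{john}
\det A=1,\qquad B_{c\sqrt h}\subset AK_h\subset B_{C\sqrt h},\qquad
A^{-T}S_h^*\subset B_{C\sqrt h}.
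\end{equation}

\begin{lemma}\label{ecc}
There is a function $\kappa\ge0$ with $\int_0^\infty\kappa^2\,dt\le C$ such that,
for $m(t)=\int_0^t\kappa$ and $h=e^{-t}\le1$,
\begin{equation}\label{ecc1}
S_h\cup S^*_h\subset B_{C\sqrt h\,e^{m(t)}},\qquad\mbox{and}\qquad
|x|\ge c\sqrt h\,e^{-m(t)}\ \mbox{ if }u(x)=h.
\end{equation}
\end{lemma}

\begin{proof}
For a unit vector $\xi$ let
\[
\ell(t)=h^{-1/2}\max_{S_h}|x\cdot\xi|,\qquad
I(t)=h^{-1}\int(x\cdot\xi)^2\,d\mu_t .
\]
The mean of $(x\cdot\xi)^2$ over the convex set $S_h$ is comparable to its
maximum, and $|x\cdot\xi|\le(1+u/h)\sqrt h\,\ell$ in $\Om$. So
$I\approx\ell^2$ by Lemma \ref{mono} and \eqref{mom}. By \eqref{div} and the
Cauchy-Schwarz inequality,
\[
2I'\ge-\ell^2\int(1+u/h)^2\,\frac{|w|}h\,d\mu_t\ge-Cb\,I .
\]
Hence $\ell(t)\ge c\exp(-C\int_0^tb)$ for every $\xi$. This means that $K_h$
contains the ball about $0$ of radius $c\sqrt h\exp(-C\int_0^tb)$, and
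\eqref{dual} then bounds $S_h^*$. Exchanging $u$ and $v$ bounds $S_h$ in terms of
the analogous function $b^*$. We take $\kappa=C(b+b^*)$. The last assertion
follows from $u(x)\le|x||Du(x)|$ and $Du(S_h)\subset C_0S_h^*$.
\end{proof}

\subsection{Obliqueness}
Let $\nu,\nu^*$ denote the unit inner normals of $\Om,\Om^*$. The next lemma is
the only place where \eqref{L} is used.

\begin{lemma}\label{obl}
Under the hypotheses of Theorem \ref{thm1}, $\nu(x_0)\cdot\nu^*(Du(x_0))>0$ for
every $x_0\in\p\Om$.
\end{lemma}

\begin{proof}
Take $x_0=0$ as base point. Since $\Om^*\subset\{y\cdot\nu^*(0)>0\}$, $u$
increases in the direction $\nu^*(0)$. If $\nu(0)\cdot\nu^*(0)<0$, then for small
$\tau>0$ the point $-\tau\nu^*(0)$ is in $\Om$ and $u<0$ there, which is
impossible. It remains to exclude the case $\nu(0)=e_n$, $\nu^*(0)=e_1$. In this
case $u_1>0$ in $\Om$ and $v_n>0$ in $\Om^*$.

\smallskip
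\noindent{\bf The case $n\ge3$.} By symmetry we may assume
$\p\Om\in C^{1,\omega_1}$. For small $r$ and $\tau=Cr\omega_1(r)$, the segment
from $\tau e_n-re_1$ to $\tau e_n$ lies in $\Om$. Let $h=e^{-t}=u(\tau e_n)$.
Since $u_1>0$, the segment lies in $S_h$. By \eqref{ecc1},
\[
r\le C\sqrt h\,e^{m(t)}\le C\tau e^{2m(t)},
\]
and $t\le C|\log r|$ by \eqref{hold}. Hence
$|\log\omega_1(e^{-s})|\le C+2m(Cs)$ for large $s$. Hardy's inequality gives
$\int_0^\infty(m(s)/s)^2ds\le4\int_0^\infty\kappa^2<\infty$. This contradicts
\eqref{L}.

\smallskip
\noindent{\bf The case $n=2$.} Write $y=Du(x)$ and consider the mixed coordinates
\[
\xi=(x_1,y_2),\qquad \zeta=(y_1,x_2).
\]
Both are injective functions of $x\in\Om$, because $Du$ is strictly monotone.
Their Jacobians $u_{22},u_{11}$ are positive. The image $\zeta(\Om)$ lies in the
open first quadrant $\mathsf Q$.

Since $Du$ preserves orientation, it sends the points of $\p\Om$ near $0$ with
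$x_1>0$ to points with $y_2<0$. On the other hand $u_2\ge c$ near a fixed point
$(0,\tau)\in\Om$. Moving along vertical segments, we see that $\xi(\Om)$ contains
a sector $G=\mathsf Q\cap\{|\xi|\le r_0\}$.

For $\xi\in G$ put $h=x\cdot y=\xi\cdot\zeta$. Then
$u(x),v(y)\le h\le|\xi||\zeta|$. By \eqref{hold}, $|x|+|y|\le C|\xi|^\gamma$, and
$|\zeta|\ge c_0>0$ on the arc $|\xi|=r_0$. Fix any $k>0$. For small $\xi\in G$,
the triangle with vertices $0$, $(0,x_2)$, $(-kx_2,x_2)$ lies in $\bom$. It then
lies in $S_h$, because $u_1>0$ and $x_1>0$. So $kx_2^2\le Ch$ by \eqref{vol}. In
the same way $ky_1^2\le Ch$. Hence $k|\zeta|^2\le C|\xi||\zeta|$, and so
\begin{equation}\label{small}
|\zeta|=o(|\xi|)\qquad\mbox{as }\xi\to0\mbox{ in }G.
\end{equation}

We contradict this by the length-area method. The map $\Psi:\xi\mapsto\zeta$
satisfies
\[
D\Psi=\frac1{u_{22}}\begin{pmatrix}F&u_{12}\\-u_{12}&1\end{pmatrix},
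\qquad \|D\Psi\|^2\le\big(1+C\omega(|\xi|^\gamma)\big)\det D\Psi .
\]
For small $r$ let $R(r)$ be the supremum of $|\Psi|$ on $G\cap\{|\xi|=r\}$. Put
$l=\log(c_0/R(r))>0$ and $E=\{\xi\in G:|\xi|>r,\ R(r)<|\Psi|<c_0\}$. Integrating
along rays, and using that $\Psi$ is injective with values in $\mathsf Q$, we get
\begin{align*}
\Big(\frac\pi2\,l\Big)^2\le\Big(\int_E\frac{\|D\Psi\|}{|\Psi||\xi|}\,d\xi\Big)^2
&\le\int_E\frac{\det D\Psi}{|\Psi|^2}\,d\xi
\int_E\frac{1+C\omega(|\xi|^\gamma)}{|\xi|^2}\,d\xi\\
&\le\frac\pi2\,l\,\Big(\frac\pi2\log\frac{r_0}r+C\Big).
\end{align*}
Thus $R(r)\ge cr$, contrary to \eqref{small}.
\end{proof}

\subsection{Blow-up limits}
For $h_j=e^{-t_j}\to0$ and $|\det A_j|=1$, consider the dual potentials
\[
u_j(x)=h_j^{-1}u\big(\sqrt{h_j}\,A_j^{-1}x\big),\qquad
v_j(y)=h_j^{-1}v\big(\sqrt{h_j}\,A_j^Ty\big)
\]
on the domains $\Om_j=h_j^{-1/2}A_j\Om$ and $\Om_j^*=h_j^{-1/2}A_j^{-T}\Om^*$.

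\begin{lemma}\label{blow}
Suppose that both boundaries are $C^1$, that $0\in\p\Om$ with
$\nu(0)\cdot\nu^*(0)>0$, and that the sets $\{u_j\le1\}$, $\{v_j\le1\}$ are
uniformly bounded. Then along a subsequence $\Om_j,\Om_j^*$ converge locally to
half-spaces, and $u_j,v_j$ converge uniformly on bounded sets to dual quadratic
forms $U,V$ with $\det D^2U=1$. The map $DU$ takes the first half-space onto the
second.
\end{lemma}

\begin{proof}
{\bf Step 1: the limit is homogeneous.} By \eqref{sym} and \eqref{grow},
$|x|+|Du_j|\le C(1+u_j)^{1-\gamma}$. As $u_j\le|x||Du_j|$, the functions $u_j$
and $Du_j$ are uniformly bounded on bounded sets, and $u_j$ is uniformly
coercive. The same holds for $v_j$. By Lemma \ref{mono}, $\{u_j\le1\}$ and
$\{v_j\le1\}$ contain balls of a fixed radius. At any base point in $B_R$ these
balls lie in the sub-level sets of some height $C_R$. The proof of \eqref{hold}
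therefore shows that $Du_j,Dv_j$ are uniformly H\"older continuous on bounded
sets.

We obtain limit domains $\cC,\cC^*$, with $0$ on their boundaries, and limit
potentials $U,V$ whose gradients are inverse homeomorphisms between them. So $U$
is strictly convex and $\det D^2U=1$. Hence $U$ is smooth in $\cC$, and likewise
$V$ in $\cC^*$. Since $\int_{t_j}^{t_j+1}b^2\to0$, we have $x\cdot DU=2U$. Thus
$V(DU)=U$, and $U,V$ are homogeneous of degree two. Extending them homogeneously,
we find
\[
\lim_{j\to\infty} M(t_j+\tau)=\int_{e^{\tau/2}\cC}e^{-U}+\int_{e^{\tau/2}\cC^*}e^{-V}.
\]
The left side does not depend on $\tau$, and both domains of integration increase
with $\tau$. So $\cC$ and $\cC^*$ are cones.

\smallskip
\noindent{\bf Step 2: splitting} (cf.\ \cite{CFT}). Let $L,L^*$ be the largest
subspaces contained in $\overline\cC,\overline{\cC^*}$, and let $\xi\in L$.
Integration along lines gives $\int_\cC U_\xi e^{-U}=0$ and
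$\int_\cC U_\xi^2e^{-U}=\int_\cC U_{\xi\xi}e^{-U}$. In terms of
$d\pi=e^{-V}dy$ on $\cC^*$ and $W=D^2V$, these identities read
\[
\int\xi\cdot y\,d\pi=0,\qquad
\int(\xi\cdot y)^2\,d\pi=\int\xi\cdot W^{-1}\xi\,d\pi .
\]
Exhaust $\cC^*$ by smooth convex domains $G_k\Subset\cC^*$. Let $\ell_k$ be
$\xi\cdot y$ minus its $\pi$-mean on $G_k$, and solve
$-\Delta\psi_k+DV\cdot D\psi_k=\ell_k$ in $G_k$ with zero Neumann data.
Integration by parts, Bochner's formula and the convexity of $G_k$ give
\[
\int_{G_k}\xi\cdot D\psi_k\,d\pi=\int_{G_k}\ell_k^2\,d\pi\ge
\int_{G_k}\big(|D^2\psi_k|^2+D\psi_k\cdot WD\psi_k\big)d\pi .
\]
Consequently
\[
\int_{G_k}\big(|D^2\psi_k|^2+|W^{1/2}(D\psi_k-W^{-1}\xi)|^2\big)d\pi
\le\int_{G_k}\big(\xi\cdot W^{-1}\xi-\ell_k^2\big)d\pi\to0 .
\]
So $W^{-1}\xi=D^2U\,\xi$ is a constant vector $\xi^*$. From
$DU(x+\tau\xi)=DU(x)+\tau\xi^*$ we get $\xi^*\in L^*$, and $\xi\cdot\xi^*>0$ if
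$\xi\ne0$. Thus $L\cap(L^*)^\perp=\{0\}$, and by symmetry
$L^*\cap L^\perp=\{0\}$. In other words, the inner product is a nondegenerate
pairing on $L^\perp\times(L^*)^\perp$.

\smallskip
\noindent{\bf Step 3: this pairing has rank at most one.} The normals of $\cC$ at
points where $\p\cC$ is differentiable span $L^\perp$. Each of them is a limit of
normals of $\Om_j$, and these are positive multiples of $A_j^{-T}\nu(x_j)$ with
$x_j\to0$. Similarly $(L^*)^\perp$ is spanned by limits of positive multiples of
$A_j\nu^*(y_j)$ with $y_j\to0$. Now
\[
A_j^{-T}\nu(x_j)\cdot A_j\nu^*(y_j)\to\nu(0)\cdot\nu^*(0)>0 .
\]
Hence any such limit normals $\xi_1,\xi_2$ of $\cC$ and $\zeta_1,\zeta_2$ of
$\cC^*$ satisfy
$(\xi_1\cdot\zeta_1)(\xi_2\cdot\zeta_2)=(\xi_1\cdot\zeta_2)(\xi_2\cdot\zeta_1)$.
So the rank is at most one.

By Step 2, and since neither cone is $\R^n$, we get $\dim L=\dim L^*=n-1$. Both
cones are therefore half-spaces. Finally $D^2U\,\xi$ is constant for each
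$\xi\in L$, and $\det D^2U=1$ determines the remaining entry of $D^2U$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\bar x=0$ as base point. We may assume that $x$ is so close to $0$ that
$u(x)=e^{-t}\le1$. Then \eqref{ecc1} gives $|Du(x)|\le C|x|e^{2m(t)}$. Here
$m(t)\le C\sqrt t$ by the Cauchy-Schwarz inequality, and $t\le C(1+|\log|x||)$ by
\eqref{hold}. This is the first estimate.

For the second, take $x$ as base point and $h=e^{-t}=cd^{1/\gamma}$, so that
$S_h\Subset\Om$. With $A$ as in \eqref{john}, the function
$h^{-1}u(\sqrt hA^{-1}\,\cdot\,)$ has bounded gradient on its sub-level set of
height one. That set therefore lies between $B_c$ and $B_C$. Since
$\|\sqrt hA^{-1}\|\le C$, the rescaled right-hand side has a uniform Dini
modulus. The interior estimate gives $|D^2u(x)|\le C\|A\|^2$, and
$\|A\|\le Ce^{m(t)}$ by \eqref{ecc1}.
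\end{proof}

We turn to Theorem \ref{thm1}. Fix a base point $0\in\p\Om$. By Lemma \ref{obl},
after a linear change of $x$ and the dual change of $y$ we have
$\nu(0)=\nu^*(0)=e_n$. Write $x=(x',x_n)$. Let $\mathcal Q$ be the set of positive
definite symmetric matrices of determinant one having $e_n$ as an eigenvector.
For $Q\in\mathcal Q$ and $r>0$ put
\[
\tilde u(x)=r^{-2}u(rQ^{-1/2}x),\qquad \tilde v(y)=r^{-2}v(rQ^{1/2}y).
\]
Their domains $\tilde\Om,\tilde\Om^*$ lie in $\R^n_+=\{x_n>0\}$. Fix a smooth
radial function $\chi$, positive in $B_{1/2}$ and zero elsewhere, with
$\int_{\R^n_+}\chi=1$. The averaged tangential Hessian of a function $\phi$,
extended by zero outside its domain, is
\[
H(\phi)=\int_{\R^n_+}\phi\,D^2_{x'}\chi\,dx .
\]
Let $N$ be a large constant, to be fixed below. We call $(Q,r)$
\emph{$\eta$-flat} if, for some $p\perp e_n$,
\begin{gather}
B_1\cap\{x_n>\eta\}\subset\tilde\Om\cap\tilde\Om^*,\label{f1}\\
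\big|\tilde u-\tfrac12|x|^2-p\cdot x\big|\le\eta\ \mbox{ in }\tilde\Om\cap B_1,
\qquad
\big|\tilde v-\tfrac12|y-p|^2\big|\le\eta\ \mbox{ in }\tilde\Om^*\cap B_1,\label{f2}\\
\big\|H\big(\tilde u-\tfrac12|x|^2-p\cdot x\big)\big\|\le\eta/N.\label{f3}
\end{gather}
Let $\varepsilon(Q,r)$ be the least $\eta$ for which \eqref{f1} alone holds. Since
$\tilde v(0)=0$, \eqref{f2} forces $|p|^2\le2\eta$. So for small $\eta$ convexity
gives
\begin{equation}\label{f4}
\tilde\Om\cap B_1\subset\{\tilde u\le1\}\subset B_4,\qquad
\tilde\Om^*\cap B_1\subset\{\tilde v\le1\}\subset B_4 .
\end{equation}

Let $\varpi(r)$ be the least common upper bound of $|\det D^2u-1|$ on $S_{r^2}$,
of $|\nu-e_n|$ on $\p\Om\cap S_{r^2}$, and of the two corresponding quantities for
$v$. Then
\begin{equation}\label{varpi}
\varpi(r)\le C\omega\big(\diam S_{r^2}+\diam S^*_{r^2}\big)\le C\omega(r^{2\gamma}).
\end{equation}
Note that $\varpi$ measures the boundaries before normalisation, so
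$\varepsilon(Q,r)$ may be much larger than $\varpi(r)$ when $Q$ is large. To
control $Q$ we use the Lyapunov function
\[
\Phi(Q)=\log\det(Q\otimes I+I\otimes Q)=\sum_{i,k}\log(q_i+q_k),
\]
where $q_i$ are the eigenvalues of $Q$. It is concave on positive definite
matrices. If $\det Q=1$, then
$\Phi(Q)=\sum_{i,k}\log\frac{q_i+q_k}{\sqrt{q_iq_k}}\ge\log\|Q\|\ge0$.

\begin{lemma}\label{step}
Given $\alpha\in(0,1)$, there are positive constants $\theta<1$, $C_1$, $N$,
$\bar\eta$, $\delta_0$, depending only on $n$ and $\alpha$, with the following
property. If $(Q,r)$ is $\eta$-flat, $0<\eta\le\bar\eta$ and
$\varpi(r)\le\delta_0\eta$, then $(Q',\theta r)$ is $\eta'$-flat for some
$Q'\in\mathcal Q$ and $\eta'>0$ satisfying
\begin{gather}
\|Q^{-1/2}Q'Q^{-1/2}-I\|\le C_1\eta,\qquad
\eta'\le\theta^\alpha\eta+C_1\varepsilon(Q,r),\label{s1}\\
\eta'+C_1\Phi(Q')\le\tfrac12\eta+C_1\Phi(Q).\label{s2}
\end{gather}
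\end{lemma}

\begin{proof}
The constants $\theta,C_1,N$ are chosen at the end, in terms of $n$ and $\alpha$
only. Consider any sequence of solutions and flat pairs with $\eta=\eta_j\to0$
and $\varpi/\eta\to0$. It suffices to prove the conclusion along a subsequence.
We mostly omit the index $j$. After a rotation in $x'$, we have
$Q=\diag(q_1,\dots,q_n)$.

\smallskip
\noindent{\bf Step 1: linearisation.} All estimates in this step are on compact
subsets of $B_1$. Put
\[
\phi_j(x)=\frac{\tilde u(x)-\frac12|x|^2-p\cdot x}\eta,\qquad
\phi_j^*(y)=\frac{\tilde v(y+p)-\frac12|y|^2}\eta,\qquad T=D\tilde u-p .
\]
Then $|\phi_j|,|\phi_j^*|\le1$, and
\begin{equation}\label{young}
\phi_j(x)+\phi_j^*(y)\ge-\frac{|x-y|^2}{2\eta},\qquad
\mbox{with equality if }y=T(x).
\end{equation}
The lower boundaries of $\tilde\Om$ and $\tilde\Om^*-p$ are graphs of
$\eta\rho_j$ and $\eta\rho_j^*$, where $\rho_j,\rho_j^*$ are convex with values in
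$[0,1]$. We may assume that they converge locally uniformly in the unit ball
$B_1'$ of $\R^{n-1}$. The limits $\rho,\rho^*$ vanish at $0$.

Whenever $x,x+\xi\in\tilde\Om\cap B_1$, convexity and \eqref{f2} give
$(T(x)-x)\cdot\xi\le\frac12|\xi|^2+2\eta$. If $x_n\ge2\sqrt\eta$, we use all
$\xi$ of length $\sqrt\eta$. Otherwise we use those with $\xi_n\ge|\xi|/2$,
together with $T_n\ge0$. In both cases $|T(x)-x|\le C\sqrt\eta$. The same bound
holds for $T^{-1}$.

The arithmetic-geometric mean inequality gives $\Delta\phi_j\ge-C\varpi/\eta$.
Since $\tilde u_n\ge0$, we also have $\p_n\phi_j\ge-2$ where $x_n\le2\eta$. Hence
\[
\hat\phi_j(x)=\phi_j(x',|x_n|+2\eta)+2|x_n|
\]
satisfies $\Delta\hat\phi_j\ge-o(1)$ as a distribution across $\{x_n=0\}$. So does
the analogous function $\hat\phi^*_j$. By Caccioppoli's inequality both are
bounded in $H^1_{loc}$. Along a subsequence they converge in $L^2_{loc}$ to
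subharmonic functions $\hat\phi,\hat\phi^*$.

By \eqref{young}, $\phi_j+\phi_j^*\circ T=-\frac\eta2|D\phi_j|^2\to0$ in
$L^1_{loc}(B_1^+)$. Since $T$ tends to the identity and its Jacobian tends to
$1$, we get $\hat\phi+\hat\phi^*=4|x_n|$. This holds everywhere, as both sides
are subharmonic. The two summands are upper semicontinuous, so they are
continuous. Let $\phi=\hat\phi-2x_n$ for $x_n\ge0$. Hartogs' lemma, together with
the lower bounds for $\p_n\phi_j,\p_n\phi_j^*$ in the strip $\{x_n\le2\eta\}$,
gives $\phi_j\le\phi+o(1)$ and $\phi_j^*\le-\phi+o(1)$ uniformly. The reverse
inequalities follow from \eqref{young} with $y-x=\pm2\eta e_n$. Thus
\[
\phi_j\to\phi,\qquad\phi_j^*\to-\phi
\]
locally uniformly, up to the lower boundaries. In particular $|\phi|\le1$,
$\phi(0)=0$ and $\|H(\phi)\|\le1/N$.

Let $\zeta\in C_c^\infty(B_1)$. The identity
$\int_{\tilde\Om}\zeta(T)\det D^2\tilde u=\int_{\tilde\Om^*-p}\zeta$ gives
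\[
\frac1\eta\int_{\tilde\Om}\big(\zeta(T)-\zeta\big)dx\to
\int\zeta(x',0)(\rho-\rho^*)\,dx' .
\]
The strip $\{x_n\le2\eta\}$ contributes $O(\sqrt\eta)$ to the left side. Outside
the strip, $\eta^{-1}(\zeta(T)-\zeta)=D\zeta\cdot D\phi_j+O(\eta|D\phi_j|^2)$.
Therefore
\begin{equation}\label{neu}
\int_{B_1^+}D\zeta\cdot D\phi\,dx=\int\zeta(x',0)(\rho-\rho^*)\,dx' .
\end{equation}

\smallskip
\noindent{\bf Step 2: the new pair.} Let $\theta\le\frac1{32}$,
$\chi_\theta=\theta^{-n}\chi(\cdot/\theta)$ and
$\mu=\sup_{B'_{1/8}}(\rho+\rho^*)$. Define the symmetric traceless matrix $X$ by
\[
X_{ik}=\int_{\R^n_+}\phi\,\p_{ik}\chi_\theta\,dx,\qquad X_{in}=0\qquad(i,k<n).
\]
Then $\|X\|\le C(n)\theta^{-2}$. By \eqref{neu}, in $B_{1/8}^+$ the function
$\phi$ is a single layer potential of size $O(\mu)$ plus a bounded harmonic
function that is even in $x_n$. Expand the latter at $0$. Its value there is
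$O(\mu)$, its gradient $\hat p$ is orthogonal to $e_n$, and its Hessian is
$X+O(\theta+\theta^{-2}\mu)$. Hence
\begin{equation}\label{tay}
R(x):=\phi(x)-\hat p\cdot x-\tfrac12x\cdot Xx\quad\mbox{satisfies}\quad
|R|\le C(n)(\theta^3+\mu)\ \mbox{ in }B_{2\theta}^+ .
\end{equation}
Also $H(R(\theta\,\cdot))=0$ by the definition of $X$.

Set $Q'=Q^{1/2}e^{\eta X}Q^{1/2}\in\mathcal Q$. Up to an orthogonal change of
$x'$, the potentials associated with $(Q',\theta r)$ are
$\theta^{-2}\tilde u(\theta e^{-\eta X/2}x)$ and
$\theta^{-2}\tilde v(\theta e^{\eta X/2}y)$. Take
$p'=\theta^{-1}e^{-\eta X/2}(p+\eta\hat p)$. The two differences in \eqref{f2} for
the new pair, divided by $\eta$, converge uniformly to
$\pm\theta^{-2}R(\theta\,\cdot)$. Moreover
$\varepsilon(Q',\theta r)\le(\mu/\theta+o(1))\eta$. So for large $j$ the pair
$(Q',\theta r)$ is $\eta'$-flat with
\begin{equation}\label{eta}
\eta'=C_2(\theta+\theta^{-2}\mu)\,\eta,\qquad C_2=C_2(n).
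\end{equation}

\smallskip
\noindent{\bf Step 3: the change of $\Phi$.} We may assume that every ratio
$q_i/q_k$ has a limit in $[0,\infty]$. Let
$c_i=\lim2\sum_kq_i/(q_i+q_k)\in[0,2n]$. By the concavity of $\Phi$ and since $X$
is traceless,
\[
\Phi(Q')-\Phi(Q)\le\eta\sum_{i\le n}c_iX_{ii}+o(\eta)
=\eta\sum_{i<n}(c_i-c_n)X_{ii}+o(\eta).
\]
By \eqref{f4} and the definition of $\varpi$, for $i<n$ we have
\[
|\p_i\rho_j|\le\frac{2\varpi}\eta\sqrt{\frac{q_n}{q_i}},\qquad
|\p_i\rho^*_j|\le\frac{2\varpi}\eta\sqrt{\frac{q_i}{q_n}} .
\]
So if $\rho$ depends on $x_i$, then $q_i/q_n\to0$. In that case $c_n-c_i\ge2$,
because the terms $k=i$ and $k=n$ each contribute $1$ and the others are
nonnegative. Likewise, if $\rho^*$ depends on $x_i$, then $c_i-c_n\ge2$.

Let $\Gamma$ be the smooth radial solution of $-\Delta\Gamma=\chi_\theta-\chi$
that vanishes outside $B_{1/2}$. It is positive in $B_{1/2}$, since
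$\int_{B_s}(\chi_\theta-\chi)>0$ for $0<s<\frac12$. Taking $\zeta=\Gamma_{ii}$ in
\eqref{neu}, we obtain
\[
X_{ii}-H(\phi)_{ii}=\int\Gamma_{ii}(x',0)(\rho-\rho^*)\,dx'
=\int\Gamma(x',0)\,(\rho_{ii}-\rho^*_{ii}),
\]
where $\rho_{ii},\rho_{ii}^*$ are nonnegative measures. The function
$\rho+\rho^*$ is convex and has its minimum $0$ at the origin, so $\mu$ is at most
$C(n)$ times the mass of $\Delta_{x'}(\rho+\rho^*)$ in $B'_{1/4}$. It follows
that
\[
\sum_{i<n}(c_i-c_n)X_{ii}\le\frac{2n^2}N-2\int\Gamma(x',0)\,\Delta_{x'}(\rho+\rho^*)
\le\frac{2n^2}N-c_*\mu,
\]
with $c_*=c_*(n,\theta)>0$.

Now fix $\theta$ with $C_2\theta\le\theta^\alpha/8$. Next fix $C_1$ larger than
$2C_2\theta^{-2}$, $C_2\theta^{-2}/c_*$ and the bound for $\|X\|$. Finally let
$N=16n^2C_1$. Since $\mu\eta\le2\varepsilon(Q,r)+o(\eta)$, \eqref{eta} gives
\eqref{s1} for large $j$. It also gives
$\eta'+C_1(\Phi(Q')-\Phi(Q))\le(\frac14+o(1))\eta$, which proves \eqref{s2}.
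\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We iterate Lemma \ref{step}, starting from an $\eta_0$-flat pair $(Q_0,r_0)$ with
$\varpi(r_0)\le\delta_0\eta_0$, and setting
\[
Q_{k+1}=Q_k',\qquad r_{k+1}=\theta r_k,\qquad
\eta_{k+1}=\max\{\eta_k',\ \varpi(r_{k+1})/\delta_0\}.
\]
The iteration continues as long as $\eta_k\le\bar\eta$.

\smallskip
\noindent{\bf Step 1: at each boundary point the $Q_k$ stay bounded.} We first
show that $\bar\eta$-flat pairs exist with $r$ arbitrarily small. Apply Lemma
\ref{blow} to the matrices in \eqref{john}. After composing them with a fixed
matrix, the limit is $U=\frac12|x|^2$ on $\R^n_+$. The directions of
$A_j^{-T}e_n$ and $A_je_n$ are the normals of $\Om_j$ and $\Om_j^*$ at $0$, so
they tend to $e_n$. After composing with matrices that tend to $I$, we may
therefore assume that $A_j$ preserves $e_n^\perp$ and the positive $e_n$-axis.
Then $(A_j^TA_j,\sqrt{h_j})$ is $o(1)$-flat.

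By \eqref{f4}, Lemma \ref{blow} also applies to any sequence of $\bar\eta$-flat
pairs with $r\to0$, and both limit half-spaces must be $\R^n_+$. Hence
$\varepsilon(Q,r)\to0$ as $r\to0$, uniformly among $\bar\eta$-flat pairs. Start
with $\eta_0=\bar\eta$ and $r_0$ small. Then \eqref{s1} keeps $\eta_k\le\bar\eta$
for all $k$. Summing \eqref{s2}, we get
\[
\frac12\sum_{k=1}^{l}\eta_k+C_1\Phi(Q_l)\le
\bar\eta+C_1\Phi(Q_0)+\frac1{\delta_0}\sum_{k\ge1}\varpi(r_k)
\qquad\mbox{for all }l .
\]
The right side is finite by \eqref{varpi} and \eqref{D}. So $\{Q_k\}$ is bounded
and $\eta_k\to0$.

\smallskip
\noindent{\bf Step 2: a uniform boundary estimate.} Let $K\ge1$, and restart the
iteration from any $\eta_0$-flat pair with $\|Q_0\|\le K$ and $r_0$ small. As long
as $\|Q_k\|\le2K$ and $\eta_k\le\bar\eta$, \eqref{f4}, \eqref{varpi} and the
smoothness of the boundaries give
$\varpi(r_k)+\varepsilon(Q_k,r_k)\le C_K\omega(r_k)$. By \eqref{s1},
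\[
\eta_{k+1}\le\theta^\alpha\eta_k+C_K\omega(r_k),\qquad
\sum_{i\le k+1}\eta_i\le\frac{\eta_0}{1-\theta^\alpha}
+C_K\int_0^{r_0}\frac{\omega(s)}s\,ds,
\]
and $\|Q_{k+1}\|\le K\exp(C_1\sum_{i\le k}\eta_i)$. Hence there are
$\eta_*=\eta_*(n,\alpha)>0$ and $\bar r_K>0$ such that, if $\eta_0\le\eta_*$ and
$r_0\le\bar r_K$, both bounds persist for all $k$. In that case
\begin{equation}\label{dec}
\eta_k\le\eta_0(r_k/r_0)^\alpha+C_K\psi(r_k),\qquad
\psi(r):=r^\alpha\int_r^1\frac{\omega(s)}{s^{1+\alpha}}\,ds .
\end{equation}
For $r\le\frac12$ we have $\psi(r)\ge c(r^\alpha+\omega(r))$ and
$\psi(r/2)\approx\psi(r)$. Also $\psi(r)\to0$ as $r\to0$.

Step 1 provides such a starting pair at each $x_0\in\p\Om$. Returning to the
original coordinates, for every $r\le\frac12$ we obtain a quadratic polynomial
$P$ with
\begin{equation}\label{camp}
C^{-1}I\le D^2P\le CI,\quad\det D^2P=F(x_0),\quad
|u-P|\le Cr^2\psi(r)\ \mbox{ in }\Om\cap B_r(x_0).
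\end{equation}
By \eqref{f4} and \eqref{sym}, we also have $|Du(x)-Du(x_0)|\le C|x-x_0|$.

We claim that these constants depend only on $\alpha$ and the data. Otherwise
there is a sequence of problems with the same data, and of boundary points, along
which the best constants tend to infinity. Along a subsequence the domains,
normals, densities and base points converge, and by \eqref{hold} so do the
potentials and their gradients. The limit problem satisfies the hypotheses of the
theorem, so it is oblique by Lemma \ref{obl}. The linear maps making
$\nu(0)=\nu^*(0)=e_n$ can thus be chosen to converge, and then $C_K,\bar r_K$ are
uniform along the subsequence. Step 1 for the limit gives $K$ and an
$\frac12\eta_*$-flat pair $(Q,r)$ with $\|Q\|\le K$ and $r\le\bar r_K$. This fixed
pair is $\eta_*$-flat for all late terms of the subsequence. Then \eqref{dec}
bounds their constants, a contradiction.

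\smallskip
\noindent{\bf Step 3: interior points.} At an interior base point allow any
positive definite $Q$ of determinant one. Call $(Q,r)$ $\eta$-flat if
$B_1\subset\tilde\Om\cap\tilde\Om^*$ and \eqref{f2} holds for some $p\in\R^n$, and
omit the normals from $\varpi$. Step 1 of the proof of Lemma \ref{step}, with no
reflection, now gives a harmonic limit $\phi$. Step 2 of that proof, with
$X=D^2\phi(0)$ and $\mu=0$, gives \eqref{s1} with $\varepsilon=0$. So
\eqref{dec} holds here as well, provided $\|Q_0\|\le K$, $\eta_0\le\eta_*$ and
$r_0\le\bar r_K$.

Let $x_0\in\Om$, let $\bar x$ be a nearest boundary point, and suppose first that
$d=|x_0-\bar x|$ is small. Step 2 gives $|F(x_0)-F(\bar x)|\le C\omega(d)$. After
an adjustment of this size to the Hessians, the polynomials at $\bar x$ therefore
give \eqref{camp} at $x_0$ for $r\ge d$. Let $P$ be the one for $r=d$. By
convexity, $|Du-DP|\le Cd\sqrt{\psi(d)}$ in $B_{d/2}(x_0)$. Hence
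$Du(B_{d/2}(x_0))$ contains a ball of radius $cd$ about $Du(x_0)$, on which $v$
differs from the Legendre transform of $P$ by at most $Cd^2\psi(d)$. So
$(Q_0,c'd)$ is $C\psi(d)$-flat, where $Q_0$ is proportional to $D^2P$. Since
$\psi(d)(r/d)^\alpha\le\psi(r)$ for $r\le d$, \eqref{dec} gives \eqref{camp} for
the remaining radii. If $d$ is bounded below, the interior $C^2$ estimate
provides a starting pair at a uniform scale.

Thus \eqref{camp} holds uniformly for all $x_0\in\bom$ and $r\le\frac12$. Each set
$\Om\cap B_r(x_0)$ contains a ball of radius $cr$. Comparing the polynomials at
consecutive dyadic radii, and at points a distance $r$ apart, we conclude that
$u\in C^2(\bom)$, that $C^{-1}I\le D^2u\le CI$, and that $D^2u$ has modulus of
continuity $C\int_0^r\psi(s)\,ds/s$. By Fubini's theorem this is \eqref{main}.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

\subsection{Failure of (D)}
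Let
\[
\Om=\Big\{x:\ \int_0^{|x'|}\omega(s)\,ds+(x_n-1)_+^2<x_n\Big\}.
\]
This is a bounded convex $C^{1,\omega}$ domain. Let $\Om^*$ be a smooth convex
domain of the same volume, invariant under the orthogonal maps of $y'$, which
coincides with $\{y_n>0\}$ near $0$. By uniqueness $Du$ commutes with these maps.
It therefore takes the axis of $\Om$ monotonically onto that of $\Om^*$. Hence
$Du(0)=0$, and $u_n=0$ on $\p\Om$ near $0$.

Suppose that $u\in C^{1,1}(\bom)$. Then $D^2u\ge cI$, and the linearised operator
$u^{ik}\p_{ik}$ is uniformly elliptic. For small $r$ the number
$\lambda(r)=\sup_{\Om\cap B_r}u_n/x_n$ lies between two positive constants. The
function $w=\lambda(r)x_n-u_n$ is a nonnegative solution of the linearised
equation in $\Om\cap B_r$. On $\p\Om$ it equals $\lambda(r)x_n$, which is at least
$cr\omega(r)$ where $|x'|\ge r/4$. The boundary weak Harnack inequality and the
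interior Harnack inequality \cite[Chapter 9]{GT} give $w\ge cr\omega(r)$ in
$B_{r/2}\cap\{x_n\ge r/16\}$.

Now use Hopf's barrier in the annuli $B_{r/8}(z)\setminus B_{r/16}(z)$, where
$z=(z',r/8)$ and $|z'|\le r/16$, with the value $cr\omega(r)$ on the inner sphere.
The barrier is at most $C\omega(r)x_n$, so it lies below $w$ on $\p\Om$. We obtain
$w\ge c\omega(r)x_n$ in $\Om\cap B_{r/16}$, that is,
$\lambda(r/16)\le\lambda(r)-c\omega(r)$. Summing over $r=16^{-k}$ contradicts the
failure of \eqref{D}. This proves $(i)$. \qed

\subsection{Failure of (L)}
Let $n\ge3$, write $z=(z_1,z_2,z'')$, and let $J=\diag(1,-1,0,\dots,0)$. We first
construct a solution of $\det D^2u=1$ whose Hessian drifts slowly along the group
$e^{sJ}$. We then perturb a cone invariant under this group so that both the
resulting domain and its gradient image are convex.

\smallskip
\noindent{\bf Step 1: the speed of the drift.} Let
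$\sigma(t)=\log^+(1/\omega(e^{-t}))$. This function is nondecreasing, and
$\int_1^\infty(\sigma/t)^2dt<\infty$ because \eqref{L} fails. In particular
$\sigma(t)\le C\sqrt t$ for $t\ge1$. Choose $\beta\in C_c^\infty((10,20))$ with
$\beta\ge0$ and $\int\beta=1$, and put
\[
a(t)=t^{-2/3}+\frac2t\int\sigma(\tau t)\beta(\tau)\,d\tau,\qquad s(t)=\int_1^ta .
\]
Then $\int_1^\infty a^2<\infty$, and for $t\ge2$ and $k\ge0$,
\begin{equation}\label{a}
a\ge t^{-2/3},\qquad |a^{(k)}|\le C_kt^{-k-1/2},\qquad
\sigma(5t)+3t^{1/3}-3\le s\le C\sqrt t .
\end{equation}
Thus $a^3$ and all derivatives of $a$ are $O(t^{-3/2})$, while $t^{-3/2}=o(a^2)$.

From now on $t=-\log|z|$ is large. We write $\psi=O_m(b)$ if
$|D_z^k\psi|\le C_kb(t)|z|^{m-k}$ for every $k\ge0$. The notation $o_m(b)$ is
defined in the same way, as $t\to\infty$. Put
\[
x=e^{s(t)J}z,\qquad q(z)=z\cdot Jz/|z|^2,\qquad \cR=z\cdot D_z .
\]
The map $z\mapsto x$ takes small spheres to strictly nested ellipsoids and has
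Jacobian $1-aq>0$. So it is a diffeomorphism between punctured neighbourhoods of
$0$. For $\nabla:=e^{sJ}D_x$ and $Y:=\nabla u$, the chain rule gives
\begin{equation}\label{chain}
\begin{gathered}
\nabla\psi=D_z\psi+\frac a{1-aq}\,\frac{Jz\cdot D_z\psi}{|z|^2}\,z,\\
\big(e^{sJ}D_x^2u\,e^{sJ}\big)_{ik}=\nabla_kY_i+\frac a{1-aq}\,\frac{(JY)_i\,z_k}{|z|^2}.
\end{gathered}
\end{equation}

\smallskip
\noindent{\bf Step 2: the solution.} In $\{z_1+z_2>0\}$ write
$\zeta=z_1+iz_2=R\cos\varphi\,e^{i\vartheta}$ and $z_3=R\sin\varphi$. Let $\Theta$
solve
\[
\Theta''-\tan\varphi\,\Theta'+\Big(6-\frac{16}{\cos^2\varphi}\Big)\Theta=0
\quad\mbox{for }|\varphi|<\frac\pi2,\qquad\Theta(0)=1,\quad\Theta'(0)=0,
\]
so that $R^2\Theta(\varphi)\sin4\vartheta$ is harmonic. Define
\[
W_1=\operatorname{Re}(\zeta^2\log\zeta)-(z_1^2-z_2^2)\log|z|
-2R^2\Theta(\varphi)\sin4\vartheta .
\]
This function is smooth and homogeneous of degree two, and
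\begin{equation}\label{W}
\Delta W_1=-(n+2)q,\qquad \p_2W_1(e_1)=-8,\qquad \p_1W_1(e_2)=8-\pi .
\end{equation}
The last term of $W_1$, which has no planar analogue, produces the signs needed
in Step 3.

Let $\Sigma\Subset\{z_1+z_2>0\}$ be a smooth neighbourhood in $\mathbb S^{n-1}$ of
the closed quarter circle from $e_1$ to $e_2$. Since $n\ge3$, we can take it so
thin that its first Dirichlet eigenvalue exceeds $2n$. We work in the cone
$\hat\Sigma$ over $\Sigma$. If $W_2$ is smooth and homogeneous of degree two, then
by \eqref{chain} the function $u_0=\frac12|z|^2+aW_1+a^2W_2$ satisfies
\[
\det D_x^2u_0=1+a\big(\Delta W_1+(n+2)q\big)+a^2(\Delta W_2+R_1)+O_0(t^{-3/2}).
\]
Here $R_1$ is smooth, homogeneous of degree zero and independent of $W_2$. The
coefficient of $a$ vanishes by \eqref{W}. By solving a Dirichlet problem for
$\Delta_{\mathbb S}+2n$ on $\Sigma$, we choose $W_2$ with $\Delta W_2=-R_1$.

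We seek $u=u_0+|z|^2\phi$, with $\phi$ a function of $(t,z/|z|)$. The equation
$\det D_x^2u=1$ becomes $\mathcal L\phi+\mathcal N(\phi)=0$, where
\[
\mathcal L\phi=\Delta(|z|^2\phi)=\phi_{tt}-(n+2)\phi_t+\Delta_{\mathbb S}\phi+2n\phi .
\]
On each piece $[t,t+1]\times\overline\Sigma$ we have $\mathcal N(0)=O(t^{-3/2})$.
For small $\phi$, the map $\mathcal N:C^{2,1/2}\to C^{1/2}$ has Lipschitz constant
at most $C(t^{-1/2}+\|\phi\|_{C^{2,1/2}})$ there.

The solution of $(\Delta_{\mathbb S}+2n)\psi=-1$ in $\Sigma$, $\psi=1$ on
$\p\Sigma$, is a positive strict supersolution for $\mathcal L$. By the maximum
principle and Schauder theory, $\mathcal L$ with zero Dirichlet data is an
isomorphism between the spaces of bounded $C^{2,1/2}$ and $C^{1/2}$ functions on
$\R\times\overline\Sigma$. Conjugation by the weight $(t^2+T_0^2)^{3/4}$ changes
$\mathcal L$ by $O(1/T_0)$. So for large $T_0$ the inverse is uniformly bounded in
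the weighted norms too. Let $\chi_0$ be a cut-off function that vanishes on
$(-\infty,0]$ and equals $1$ on $[1,\infty)$. For large $T_0$, the map
$\phi\mapsto-\mathcal L^{-1}(\chi_0(t-T_0)\mathcal N(\phi))$ is a contraction of a
ball of fixed radius in the weighted space. Its fixed point is $O(t^{-3/2})$ in
$C^{2,1/2}$. By interior Schauder estimates, the same bound holds for all
derivatives on compact subsets of $\Sigma$.

We have found a solution of $\det D_x^2u=1$ for large $t$. By \eqref{chain}, on
closed subcones of $\hat\Sigma$ it satisfies $e^{sJ}D_x^2u\,e^{sJ}=I+O_0(a)$, so
$D^2_xu>0$. Its gradient $y=D_xu$ is given by
\begin{equation}\label{Y}
y=e^{-sJ}Y,\qquad Y=z+a(qz+DW_1)+a^2\hat Y(z)+O_1(t^{-3/2}),
\end{equation}
with $\hat Y$ homogeneous of degree one. In particular $\cR Y=Y+o_1(a^2)$, and
$y\to0$ as $z\to0$.

\smallskip
\noindent{\bf Step 3: the domains.} Let $G_0(z)=z_1z_2-A|z''|^2$. Fix $A$ so large
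that the cone $\cC=\{G_0\ge0,\ z_1+z_2>0\}$ is contained in $\hat\Sigma$. For
large constants $K$ and $T$, chosen in this order, put
\begin{gather*}
\delta(t)=K\int_t^\infty a^2,\qquad\epsilon(t)=e^{T-t},\\
\hat G=G_0(z)-\delta|z''|^2+a(z_2^2-z_1^2),\qquad G=\hat G-\epsilon|z|^2 .
\end{gather*}
The definition of $\delta$ is where we need $\int^\infty a^2<\infty$. On
$\{G\ge0\}$ we have $\epsilon\le1$, that is, $t\ge T$. We also have
$G_0\ge-a|z|^2$ there, so this set lies in a fixed closed subcone of
$\hat\Sigma$. Let $\mathcal D$ be the component of $\{G>0\}$ that contains
$\tau(e_1+e_2)$ for small $\tau>0$, and set
\[
\Om=x(\mathcal D),\qquad\Om^*=y(\mathcal D).
\]

We treat the two domains together. Let $p$ stand for $x$ or $y$, and in the second
case interchange the indices $1$ and $2$ throughout, which turns $-J$ into $J$. In
both cases
\begin{gather}
p=e^{sJ}Z,\qquad Z=z+O_1(a),\qquad\cR Z=Z+o_1(a^2),\label{p1}\\
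(\cR-2)\hat G=-Ka^2|z''|^2+o_2(a^2),\label{p2}\\
\hat G=G_0(Z)-\delta|Z''|^2+aP(z)+o_2(a),\qquad P(e_1)<0<P(e_2),\label{p3}
\end{gather}
where $P$ is smooth, homogeneous of degree two and independent of $K$ and $T$.
Indeed, for $x$ we have $P=z_2^2-z_1^2$. For $y$, before the interchange,
\eqref{Y} gives
\[
P=z_2^2-z_1^2-DG_0\cdot(qz+DW_1).
\]
By \eqref{W}, this equals $7$ at $e_1$ and $\pi-7$ at $e_2$.

\smallskip
\noindent{\bf Step 4: convexity.} Let $E=p\cdot D_p$. By \eqref{p1},
\[
e^{sJ}D_p=(I+O_0(a))D_z,\qquad E=\cR+a\,Jp\cdot D_p+o_1(a^2)\cdot D_z .
\]
The vector field $Jp\cdot D_p$ annihilates $G_0(Z)=G_0(p)$ and $|Z''|=|p''|$. So
\eqref{p3} gives $Jp\cdot D_p\hat G=a\,Jz\cdot DP+o_2(a)$. Together with
\eqref{p2}, this shows that
\begin{equation}\label{euler}
V:=EG-2G=-a^2P_K-\epsilon|z|^2+o_2(a^2+\epsilon),\qquad
P_K:=K|z''|^2-Jz\cdot DP,
\end{equation}
uniformly in $T$. The only unit vectors of $\p\cC$ with $z''=0$ are $e_1$ and
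$e_2$. By Euler's identity, $P_K(e_1)=-2P(e_1)>0$ and $P_K(e_2)=2P(e_2)>0$. So we
can fix $K$ such that $P_K\ge c|z|^2$ in a conical neighbourhood of $\p\cC$.

We claim that, for large $T$, at each point $z_0$ of $\{G=0\}$ the gradient $D_pG$
is nonzero and $D_p^2G$ is negative definite on the tangent plane. Let
$t_0=-\log|z_0|$. Replace $p$ by the linear coordinates
$|z_0|^{-1}e^{-s(t_0)J}p$ and $G$ by $G/|z_0|^2$. This does not change $E$. Near
the point, $G$ is then $C^2$-close to $G_0(p)-\epsilon(t_0)|p|^3$, with an error
that tends to $0$ as $T\to\infty$.

Suppose first that $\epsilon(t_0)\le\epsilon_*$, where $\epsilon_*$ is a small
constant. Then the point is close to $\p\cC$, and $|DG|\ge c$. Put
$\xi=DG/|DG|^2$. Since $p\cdot DG=V$ at the point, the vector $\tau_0=p-V\xi$ is
tangent. Differentiating the definition of $V$ gives $D^2G\,p=DG+DV$. Hence, by
\eqref{euler},
\begin{align*}
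D^2G(\tau_0,\tau_0)&=EV-V+O\big((a^2+\epsilon)^2\big)\\
&=-a^2P_K(z_0/|z_0|)-2\epsilon+o(a^2+\epsilon)+O(\epsilon^2)\le-c(a^2+\epsilon).
\end{align*}
For a unit tangent vector $\tau\perp\tau_0$, the same identity gives
$D^2G(\tau_0,\tau)=O(a^2+\epsilon)$. Also $D^2G(\tau,\tau)\le-c$, because the
corresponding inequality holds for $G_0$ on $\p\cC$. These three estimates prove
the claim when $\epsilon_*$ is small and $T$ is large.

If $\epsilon_*\le\epsilon(t_0)\le1$, the claim follows from $C^2$-closeness once
$T$ is large. Indeed, on the zero set of $G_0-\epsilon(t_0)|p|^3$ the radial
derivative does not vanish. This set is also the zero set of
$\sqrt{G_0}-\sqrt{\epsilon(t_0)}\,|p|^{3/2}$, whose Hessian is negative definite
inside $\cC$.

Next, $p_2>0$ on $\overline{\mathcal D}\setminus\{0\}$. For if $Z_2=0$ and $G\ge0$,
then \eqref{p3} gives $A|Z''|^2\le aP(z)+o(a)|z|^2$. This forces $z/|z|$ to be
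close to $e_1$, where $P<0$, a contradiction.

We now use Tietze's theorem \cite{Va}: a connected open set that is locally convex
at each boundary point is convex. It shows that every component of
$\Om\cap\{x_2>\tau\}$, $\tau>0$, is convex. Any two points of $\Om$ lie in one such
component for small $\tau$, so $\Om$ is convex. Since $D^2_xu>0$ on
$\bom\setminus\{0\}$, the continuous map $D_xu$ is then injective on $\bom$. Hence
$\p\Om^*=y(\p\mathcal D)$, and the same argument shows that $\Om^*$ is convex.
Thus $u$ solves \eqref{MA} with $f=g=1$, and $Du(0)=0$.

\smallskip
\noindent{\bf Step 5: the normals.} Both boundaries are smooth away from $0$. As
$t\to\infty$ with $T$ fixed, we have $\epsilon=o(a)$, and \eqref{p3} gives
\[
e^{-s}\p_{p_2}G=Z_1+a\,\p_2P+o(a)|z|,\qquad |\p_{p_i}G|\le C|z|\quad(i\ne2).
\]
Consider points of $\p\mathcal D$. If $z/|z|$ stays away from $e_2$, then
$Z_1\ge c|z|$. If $z/|z|$ is near $e_2$, then \eqref{p3} gives
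$Z_1\ge-aP/z_2+o(a)|z|$, and $\p_2P-P/z_2$ takes the value $P(e_2)>0$ at $e_2$. In
either case $\p_{p_2}G\ge cae^s|z|$. By \eqref{a}, the inner normal satisfies
\begin{equation}\label{nor}
|\nu(p)-e_2|\le Ce^{-s}/a\le C\omega(e^{-5t}).
\end{equation}
So the boundary is $C^1$ at $0$, with normal $e_2$. Undoing the interchange of
indices, we have $\nu(0)=e_2$ and $\nu^*(0)=e_1$.

Since $|D_p^2G|\le Ce^{2s}$ and $\log|p|=-t+O(\sqrt t)$, the curvature of the
boundary at $p$ is at most $Ce^{s+t}/a\le C|p|^{-2}$. Let $p,\bar p$ be boundary
points with $r=|p-\bar p|$ small. If $|p|\ge r^{1/4}$, then
$|\nu(p)-\nu(\bar p)|\le Cr^{1/2}\le C\omega(r)$, because $\sigma(t)\le C\sqrt t$.
Otherwise both points have $t\ge\frac15|\log r|$, and \eqref{nor} gives the same
bound. Hence both domains are $C^{1,\omega}$.

Finally, let $z=e^{-t}e_2$ with $t$ large. Then $x=e^{-t-s}e_2$ lies on the inner
normal of $\Om$. By \eqref{Y} and \eqref{a},
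\[
\frac{|Du(x)|}{|x|}\ge\frac12e^{2s(t)}\ge e^{\sigma(5t)}\ge\frac1{\omega(|x|)} .
\]
This proves $(ii)$. \qed

\begin{remark}\label{rem}
The construction used only that $\sigma$ is nondecreasing and unbounded, with
$\sigma/t\in L^2(1,\infty)$. Given any function $\Lambda(t)=o(\sqrt t)$, choose
$t_k\ge16^k$ with $\Lambda(t_k)\le4^{-k}\sqrt{t_k}$, and take
\[
\sigma=\sum_{k\ge1}2^{-k}\sqrt{t_k}\;\mathbf 1_{[t_k,\infty)},\qquad
\omega(e^{-t})=e^{-\sigma(t)} .
\]
Then $\sigma(t_k)-\Lambda(t_k)\to\infty$. We obtain convex $C^1$ domains in
$\R^n$, $n\ge3$, with constant densities, for which the bound
$|Du(x)-Du(0)|\le C|x|e^{\Lambda(|\log|x||)}$ fails for every $C$. So the order of
the exponent in \eqref{rough} is optimal.
\end{remark}

\end{document}
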